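\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\allowdisplaybreaks

\begin{document}
\title{The opening of a ball of vacuum for multidimensional compressible
Navier-Stokes equations with degenerate viscosity coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Spherically symmetric finite-energy solutions of the isentropic Navier-Stokes
equations are constructed in which a ball of gas with positive density passes
through a singularity and becomes a hollow shell, bounded inside by a new free
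boundary. There is no external force, and the viscosity coefficients are
proportional to $\rho^\theta$, $0<\theta\le1$. The solutions are limits of
vacuum-free flows around a solid core whose radius tends to zero. Thus the
central vacuum region that this classical approximation leaves as a possibility
does occur. The initial data can be $C^\infty$ for an open set of
three-dimensional systems, and $W^{1,l}$, $l>2$, for every two-dimensional
system with positive bulk viscosity, including the viscous shallow water
equations. The exponent with which the cavity opens is also determined.
\end{abstract}

\section{Introduction}\label{sec1}
Consider the Navier-Stokes system for an isentropic compressible fluid in
$\mathbb{R}^n$, $n\ge2$:
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t\rho+\mathrm{div}(\rho\vec u)=0,\\
\partial_t(\rho\vec u)+\mathrm{div}(\rho\vec u\otimes\vec u)+\nabla P
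=\mathrm{div}\,\Sigma,\qquad
\Sigma=\mu(\nabla\vec u+\nabla\vec u^{\top})+\lambda(\mathrm{div}\,\vec u)I,
\end{array}\right.
\end{equation}
with
$$P=K\rho^\gamma,\qquad \mu=c_1\rho^\theta,\qquad\lambda=c_2\rho^\theta .$$
At time zero the gas fills the unit ball, is surrounded by vacuum, and
$$(\rho,\vec u)|_{t=0}=\Big(\rho_0(r),u_0(r)\frac{\mathrm{x}}{r}\Big),
\qquad r=|\mathrm{x}|<1 .$$
For a spherically symmetric flow $(\rho(r,t),u(r,t)\mathrm{x}/r)$ we use the
mass coordinate $x=\int_0^r\rho(y,t)y^{n-1}dy\in(0,\bar x)$. With
$\nu=2c_1+c_2$, the system becomes
\begin{equation}\label{lag}
\left\{\begin{array}{l}
\partial_t\rho=-\rho^2\partial_x(r^{n-1}u),\\
\partial_tu=r^{n-1}\partial_x\big(\nu\rho^{1+\theta}\partial_x(r^{n-1}u)-P\big)
-2c_1(n-1)r^{n-2}u\,\partial_x\rho^\theta,\\
\partial_tr=u,\qquad\partial_xr^n=n/\rho .
\end{array}\right.
\end{equation}
The singularity at $r=0$ is usually avoided by inserting a solid core of radius
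$a>0$. The boundary conditions are then
\begin{equation}\label{bc}
\begin{array}{ll}
r=a,\quad u=0&\text{at the inner end},\\[2pt]
\nu\rho^{1+\theta}\partial_x(r^{n-1}u)-2c_1(n-1)\rho^\theta u/r=P&\text{at the outer end}.
\end{array}
\end{equation}
Chen and Zhang \cite{CZ} solved the problem with a core locally in time, for
densities vanishing continuously at the outer boundary. They showed that the gas
continues to fill the whole region between the core and that boundary.

What remains of this conclusion when $a\to0$? The question goes back to Hoff
\cite{Hoff}, who obtained spherically symmetric solutions with constant
viscosities as limits of flows around small cores. In such a limit the fluid
occupies a region $r>R(t)$, and the construction does not decide whether $R(t)$
can become positive. In one dimension with constant viscosity, Hoff and Smoller
\cite{HS} proved that no open vacuum region can appear. Near vacuum,
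density-dependent viscosities are the ones suggested by kinetic theory
\cite{LXY}, and they also arise in shallow water models \cite{BD,Marche}.

In this paper we prove that, for such viscosities, $R(t)$ can become positive.
We follow the solution through the time $T$ at which the central density
vanishes. A ball of vacuum opens immediately after $T$, and its radius grows like
$(t-T)^{1/\sigma+o(1)}$ with an explicit, generally irrational, $\sigma$. At the
new free boundary the density vanishes like a power $x^\alpha$, $0<\alpha<1$, of
the mass coordinate. So the type of boundary behavior imposed on the data in
\cite{CZ} is created by the equations.

The mechanism can be read from an identity of \cite{CZ}, recalled in
(\ref{gid}) below. If inertia and pressure are dropped, it says that
$r^\beta\partial_x\rho^\theta$ is constant along particle paths, for a certain
$\beta>0$. Under our assumptions this puts an upper bound on the volume that a
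given mass around the center can fill without a hole. The main difficulty is to
control inertia near the singular point, where the velocity gradient is
unbounded. We do this with barriers for the volume flux $r^{n-1}u$ which are
adapted to the current central density and hold on both sides of $T$, uniformly
in $a$ (Lemma \ref{Lbar}). They imply that the total effect of inertia on each
particle is small (Lemma \ref{Line}). A further barrier forces the cavity to open
(Proposition \ref{Popen}).

For limits of flows around a core and the possible vacuum at the center, see also
Hoff-Jenssen \cite{HJ}, Xin-Yuan \cite{XY}, Guo-Jiu-Xin \cite{GJX}, Guo-Li-Xin
\cite{GLX} and Chen-Huang-Zhu \cite{CHZ}. Under the Bresch-Desjardins relation
$c_2=2(\theta-1)c_1$, global regularity without cavitation has been proved for
large, sufficiently regular symmetric data in various ranges of $(\gamma,\theta)$;
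see Chen-Zhang-Zhu \cite{CZZ1,CZZ2,CZZ3}, Huang-Meng-Zhang \cite{HMZ}, Lei
\cite{Lei} and Huang-Li \cite{HL}. For the disappearance of vacuum, see Li-Li-Xin
\cite{LLX} and Lei-Liang \cite{LL}. Singularities with unbounded density were
constructed by Merle-Rapha\"el-Rodnianski-Szeftel \cite{MRRS} and, for degenerate
viscosities, by Chen-Liu-Zhu \cite{CLZ}. The formation of vacuum is described as
an open problem in \cite{HMZ,CLZ}. The phenomenon found here is a viscous
counterpart of Ball's cavitation in nonlinear elasticity \cite{Ball}.

To state the assumptions, put
$$\beta=\frac{2c_1\theta(n-1)}{\nu},\qquad
D=n\theta-\beta=\theta\,\frac{2c_1+nc_2}{2c_1+c_2}.$$
The number $k$ below is the order of the minimum of $\rho_0$ at the center.
Smooth data correspond to $k=2$.

(A1) $0<\theta\le1<\gamma$, $c_1>0$, $2c_1+nc_2>0$, and
\begin{equation}\label{A1}
0<k\le2,\qquad k<D,\qquad \frac D\theta<2+n(1-\theta)\eta,
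\quad\text{where }\eta=\frac{k}{D-k}.
\end{equation}

(A2) $\rho_0\in C([0,1])$, and on $[0,1)$ it is a positive smooth function of
$r^k$. For some $M\ge1$ and $\varepsilon\in(0,1]$,
$$\frac1M\le\frac{\rho_0}{(\varepsilon+r)^{n\eta}}\le M,\qquad
\frac1M\le\Big(\frac{\varepsilon+r}{r}\Big)^k\frac{r\rho_0'}{\rho_0}\le M
\qquad\text{for }0<r^n\le\tfrac12,$$
$$|\rho_0'|\le M\rho_0\quad\text{for }\tfrac12\le r^n\le\tfrac78,\qquad
\rho_0'\le-\rho_0/M\quad\text{for }\tfrac34\le r^n<1 .$$

(A3) $u_0/r$ is a smooth function of $r^2$ on $[0,1]$, and
$\Lambda\le u_0/r\le M\Lambda$ for some $\Lambda>0$.

\smallskip
We also set
\begin{equation}\label{exps}
\alpha=\frac{\beta+k}{n\theta},\qquad p_0=\frac{\beta}{n\theta},\qquad
\chi=\frac2n-1+p_0+(1-\theta)\eta .
\end{equation}
The last two conditions in (\ref{A1}) say that $\alpha<1$ and $\chi>0$. We write
$f\asymp g$ if $f/g$ lies between two positive constants.

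By a \emph{finite-energy weak solution} we mean a pair $(\rho,\vec u)$ with the
following properties. It solves (\ref{NS}) classically, with $\rho$ positive and
bounded, in a region $\{R(t)<r<b(t),\ 0<t\le1\}$, where $R\ge0$ and $b$ are
continuous. It satisfies the energy inequality. Finally, when $\rho$, $\vec u$
and $\Sigma$ are extended by zero, (\ref{NS}) and the initial conditions hold in
the sense of distributions on all of $\mathbb{R}^n\times[0,1)$.

\begin{thm}[Opening of a cavity]\label{T1}
Assume (A1) and fix $M$. There are $d>0$ and a positive function $\varepsilon_0$
with the following property. If (A2), (A3) hold with $0<\Lambda\le d$,
$0<K\le d\Lambda$ and $\varepsilon\le\varepsilon_0(\Lambda)$, then there are a
spherically symmetric finite-energy weak solution and a time $T\in(0,\frac12]$
such that:
\begin{enumerate}
\item[(i)] For $t<T$ we have $R(t)=0$. In the set $\{r<b(t),\ 0\le t<T\}$, which
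contains the center, $\rho$ is continuous and positive, and locally
$\nabla\vec u\in L^\infty$ and $\nabla\rho\in L^\infty_tL^l_{\mathrm x}$ for some
$l>n$. If $k=2$, the solution is $C^\infty$ in this set.
\item[(ii)] $R(T)=0$, and $\rho(r,T)\asymp r^{n\eta}$ as $r\to0$.
\item[(iii)] For $T<t\le1$ the radius $R(t)$ is positive and nondecreasing. Thus
$\rho(\cdot,t)=0$ in the ball $r<R(t)$. Moreover
$\rho(r,t)\asymp(r-R(t))^{\alpha/(1-\alpha)}$ as $r\downarrow R(t)$.
\end{enumerate}
Near the outer boundary, $\rho\asymp\rho_0$ along particle paths.
\end{thm}

\begin{thm}[Vanishing core]\label{T2}
Under the assumptions of Theorem \ref{T1}, for every small $a>0$ the problem
(\ref{lag}), (\ref{bc}) with the approximate data (\ref{data1}), (\ref{data2})
has a classical solution $(\rho^a,u^a)$ on $0<t\le1$ with $\inf\rho^a>0$. Every
sequence $a\to0$ has a subsequence along which these solutions converge, locally
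uniformly in $(0,\bar x)\times[0,1]$, to a solution as in Theorem \ref{T1}. In
particular, there is $R_0>0$ such that
\begin{equation}\label{empty}
\lim_{a\to0}\ \sup_{a\le r\le R_0}\rho^a(r,1)=0 .
\end{equation}
\end{thm}

\begin{rem}
For $n=2$, and for $n=3$ with $c_2<2c_1$, we have $D<2\theta$, so (\ref{A1})
holds for every $k\in(0,D)$. This covers the viscous shallow water equations
($n=\gamma=2$, $\theta=1$) with $\lambda=0$, where $D=1$, and with
$\lambda=2\mu$, where $D=3/2$. For $\lambda=0$, smoother data produce no cavity
\cite{CZZ1,CZZ2}, so a restriction on $k$ is needed. For $n\ge3$ and
$2/n<\theta<1$, the value $k=2$ is allowed for an open interval of ratios
$c_2/c_1$. For $n=3$ it is allowed whenever
$$\tfrac23<\theta\le\tfrac89,\qquad(3\theta-2)c_2>(4-2\theta)c_1 .$$
\end{rem}

\begin{rem}
Admissible data, with $M$ independent of $\varepsilon$, are
$$\rho_0=(\varepsilon^k+r^k)^{n\eta/k}\phi(r),\qquad u_0=\Lambda r .$$
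Here $\phi$ is smooth and positive on $[0,1)$, equals $1$ for $r^n\le\frac12$,
and satisfies $\phi'\le-(2n\eta+1)\phi$ for $r^n\ge\frac34$. It may vanish at
$r=1$ like any power, or not at all. For $n=3$, $\theta=\frac56$, $c_2=8c_1$,
$k=2$ this gives $\rho_0=(\varepsilon^2+r^2)^{18}\phi$. The smallness of $K$ is
only a choice of units: if $(\rho,\vec u)$ solves (\ref{NS}), then
$(\rho,s\vec u)(s\mathrm x,s^2t)$ solves it with $s^2K$ in place of $K$.
\end{rem}

One exponent governs both sides of the singular time.

\begin{thm}[Rate of opening]\label{T3}
Let $\sigma$ be the unique root in $(0,n)$ of
$$(n-\sigma)(n\theta\eta-\sigma)=n\beta\eta .$$
Every limit solution in Theorem \ref{T2} satisfies
$$R(t)=(t-T)^{1/\sigma+o(1)}\ \text{ as }t\downarrow T,\qquad
\rho(0,t)=(T-t)^{n\eta/\sigma+o(1)}\ \text{ as }t\uparrow T .$$
\end{thm}

In the three-dimensional example above, $\sigma=(33-\sqrt{777})/2\approx2.56$,
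so the new free boundary starts with infinite speed. We do not prove uniqueness
after time $T$, and our results do not cover constant viscosities.

Section \ref{sec2} contains estimates that are uniform in the radius of the core.
Theorems \ref{T1} and \ref{T2} are proved in Section \ref{sec3}, and Theorem
\ref{T3} in Section \ref{sec4}. The proofs of four lemmas are collected in
Section \ref{sec5}. Unless stated otherwise, the positive constants
$c,C,d_i$ and those implicit in $\asymp$ depend only on
$n,\gamma,\theta,c_1,c_2,k,M$, and $\Lambda$ and $K/\Lambda$ are small in terms
of these. We often use the relations
\begin{equation}\label{rel}
(1+\eta)k=\eta D,\qquad \eta\theta(1-\alpha)=\frac kn,\qquad
(1+\eta)(1-\alpha)=1-p_0 .
\end{equation}

\section{Some \textit{a priori} estimates}\label{sec2}
We work with the variables
$$V=r^n,\qquad q=\partial_tV=nr^{n-1}u,\qquad Z=\rho^\theta,\qquad
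g=\frac\nu\theta r^\beta\partial_xZ .$$
The subscript $0$ denotes their values for the data $(\rho_0,u_0)$, as functions
of $x$. Define $x_1,x_2$ by $V_0(x_1)=\frac12$ and $V_0(x_2)=\frac34$. On
$(0,x_1]$, assumption (A2) and the relation $n\theta\eta-k=\eta(\beta+k)$ give
$$x\asymp(\varepsilon+r)^{n\eta}r^n,\qquad
g_0=\nu r^{\beta+1-n}\rho_0^{\theta-2}\rho_0'(r)
\asymp\big((\varepsilon+r)^{\eta}r\big)^{\beta+k-n}.$$
Hence
\begin{equation}\label{g0}
g_0\asymp x^{\alpha\theta-1}\text{ on }(0,x_1],\qquad
|g_0|\le C\text{ where }\tfrac18\le V_0\le\tfrac78,\qquad
g_0\le-c\text{ on }[x_2,\bar x).
\end{equation}
Fix a constant $g_*>0$ with $|g_0|\ge g_*$ outside $(x_1,x_2)$.

The problem with a core is posed on $\delta\le x\le\bar x-\delta$, where
$\delta^{1-\alpha\theta}=a^{2n+1}$. We take $a$ so small that
$V_0(\delta)\le a^n\le\frac1{100}$ and $V_0(\bar x-\delta)>\frac78$. The initial
density $\rho_0^a$ is defined by
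\begin{equation}\label{data1}
\rho_0^a(x)=\rho_0(x)\ \text{ if }r_0(x)\ge a,\qquad
\partial_x(\rho_0^a)^\theta=\min\{1,r_0/a\}^\beta\,\partial_x\rho_0^\theta,
\end{equation}
and the initial position and velocity by
\begin{equation}\label{data2}
V_0^a=a^n+n\int_\delta^x\frac{dy}{\rho_0^a},\qquad
q_0^a=n\frac{u_0}{r_0}(V_0^a-a^n).
\end{equation}
Since $\rho_0^a\ge\rho_0$, we have $\max\{V_0,a^n\}\le V_0^a\le V_0+a^n$.
Therefore $g_0^a$ is $g_0$ times a factor in $[1,2]$, and it also satisfies
(\ref{g0}).

For fixed $a$, (\ref{lag})--(\ref{bc}) is a uniformly parabolic equation in one
space variable coupled with ordinary differential equations. By the standard
local theory (see \cite[Ch.~2]{AKM}, and \cite[Ch.~IV]{LSU} for the linear
estimates), it has a unique local solution with $\rho,u\in C_tH^1_x$ and
$u\in L^2_tH^2_x$. This solution is classical for $t>0$, and it continues as long
as $\rho$, $1/\rho$, $\partial_x\rho$ and $u$ stay bounded. In this section we
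omit the superscript $a$ on the solution and write
$$W=V-a^n,\qquad y=x-\delta,\qquad\cL(t)=\rho(\delta,t)^{1/\eta}.$$

\begin{prop}\label{Pen}
With $\partial_r=\rho r^{n-1}\partial_x$,
$$\frac{d}{dt}\int\Big(\frac{u^2}2+\frac{K\rho^{\gamma-1}}{\gamma-1}\Big)dx
+\int\rho^{\theta-1}\Big\{2c_1\Big(u_r^2+(n-1)\frac{u^2}{r^2}\Big)
+c_2\Big(u_r+(n-1)\frac ur\Big)^2\Big\}dx=0 .$$
The expression in braces is at least $c(u_r^2+u^2/r^2)$.
\end{prop}
\begin{proof}
Test the second equation of (\ref{lag}) with $u$. The boundary terms vanish by
(\ref{bc}). The lower bound follows from $c_1>0$ and $2c_1+nc_2>0$.
\end{proof}

We shall also use $V$ as a space variable, so that
$\partial_V=\frac\rho n\partial_x$ and $q_V=\mathrm{div}\,\vec u$. Put
$$\kappa=\beta+1-n,\quad A=\frac{K\gamma}{\nu}\rho^{\gamma-\theta},\quad
S=\frac{VZ_V}{Z},\quad\tau=\frac{\rho^{1-\theta}r^2}{n^2\nu},\quad
F=\frac{SAV}{\theta}.$$
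For functions $w,f$ of $(V,t)$, define
$$\cP_wf=\tau\Big(f_t+wf_V-\frac{n-1}{n}\frac{wf}{V}\Big)-V^2f_{VV}-S(Vf_V-p_0f).$$

\begin{lem}\label{Lid}
At fixed $x$,
\begin{equation}\label{gid}
\partial_t(g+r^\kappa u)=\frac\kappa n\,r^\kappa u\,\partial_t\log V-Ag .
\end{equation}
As a function of $(V,t)$, the flux $q$ satisfies
\begin{equation}\label{qeq}
\cP_qq+F=0,
\end{equation}
with $q=0$ at the core and $q_V-p_0q/V=A/\gamma$ at the outer boundary.
\end{lem}
\begin{proof}
Identity (\ref{gid}) is from \cite[Lemma 2.1]{CZ}. Indeed, since
$\partial_tZ=-\theta\rho^{1+\theta}\partial_x(r^{n-1}u)$, the momentum equation
reads $r^\kappa\partial_tu=-\partial_tg-Ag$. The same equation can be written
$$\partial_tu=\frac{n\nu r^{n-1}}{\rho}
\Big\{Zq_{VV}+Z_V\Big(q_V-\frac{p_0q}{V}-\frac A\theta\Big)\Big\}.$$
Along particle paths the derivative of $q$ is
$nr^{n-1}\partial_tu+\frac{n-1}nq^2/V$, and (\ref{qeq}) follows. The boundary
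conditions are (\ref{bc}).
\end{proof}

Call $f$ a \emph{supersolution} if $\cP_wf+F\ge0$ with $w=q$ or with $w=f$, and a
\emph{subsolution} if the reverse inequality holds. Since
$$\cP_ff-\cP_qf=\tau\Big(f_V-\frac{n-1}{n}\frac fV\Big)(f-q),$$
the difference $f-q$ satisfies a linear parabolic inequality in either case. So a
supersolution that is above $q$ on the parabolic boundary stays above $q$. At the
outer boundary it is enough that $f_V-p_0f/V\ge A/\gamma$. Subsolutions are
treated in the same way. The proof of this comparison principle only examines a
first contact point. It therefore applies to the minimum of two functions, each
satisfying the inequality where it is the smaller one. It also applies to barriers
that are only Lipschitz in $t$, if the inequality holds for their Dini derivatives.

The uniform estimates rest on the following continuation statement.

\begin{prop}\label{Pboot}
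Suppose that on an interval $[0,t']\subset[0,1]$ of existence
\begin{equation}\label{boot}
|V-V_0|\le\frac1{20},\qquad|g-g_0^a|\le\frac14(|g_0^a|+g_*).
\end{equation}
Then (\ref{boot}) holds on $[0,t']$ with both right-hand sides halved.
\end{prop}

The next three lemmas assume (\ref{boot}). They are proved in Section \ref{sec5}.

\begin{lem}\label{Lden}
On $[\delta,x_1]$,
\begin{gather}
\partial_xZ\asymp x^{\alpha\theta-1}V^{-\beta/n},\label{Zx}\\
0\le\rho^{D/n}-\cL^{\eta D/n}\le Cy^{k/n},\qquad\rho\le C(\cL+W)^\eta,\label{rhoup}\\
ny/\rho\le W\le ny/\cL^\eta,\label{Wb}\\
WZ_V/Z\le C(W/\cL)^{k/n}\quad\text{if }W\le\cL.\label{flat}
\end{gather}
Moreover $\rho\le C$ everywhere. Where $\frac18\le V_0\le\frac78$ we have
$\rho\ge c$ and $|\partial_x\rho|\le C$. On $[x_2,\bar x-\delta]$ we have
$\partial_x\rho\le0$ and $\rho\asymp\rho_0$. Finally, $\rho$ has a positive lower
bound depending on $a$ and the data, but not on $t'$.
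\end{lem}

\begin{lem}\label{Lbar}
There is $d_0>0$ such that
\begin{gather}
d_0\Lambda W\le q\le C\Lambda V(V+\cL)^{p_0-1},\label{qb}\\
0\le-\cL'\le C\Lambda(\cL+a^n)^{p_0}.\label{Lb}
\end{gather}
\end{lem}

By (\ref{rhoup}) and (\ref{qb}), the local Reynolds number is small:
\begin{equation}\label{Re}
\tau\le C(V+\cL)^{\chi+1-p_0},\qquad
0\le\tau q/V\le C\Lambda(V+\cL)^\chi\qquad\text{on }[\delta,x_1].
\end{equation}

\begin{lem}\label{Line}
Let $\cI=x^{1-\alpha\theta}r^\kappa u$ and
$$J(x;t_1,t_2)=\sup_{[t_1,t_2]}\cI+\int_{t_1}^{t_2}\cI\,\partial_t\log V\,dt .$$
Then $J\le C\Lambda$ for all $x$. For $2\delta\le x\le x_1$,
\begin{equation}\label{Jb}
J(x;t_1,t_2)\le C\Lambda\Big\{\Big(\frac{x}{V(x,t_1)}\Big)^{\chi/\eta}+V(x,t_2)^\chi\Big\}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Proposition \ref{Pboot}]
By (\ref{qb}), $|V-V_0|\le a^n+C\Lambda\le\frac1{40}$. Integrate (\ref{gid}) in
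time and use Lemma \ref{Line}, $A\le CK$ and (\ref{g0}). This gives
$$|g-g_0^a|\le C\Lambda x^{\alpha\theta-1}+CK(|g_0^a|+g_*)
\le C(\Lambda+K)(|g_0^a|+g_*),$$
and $C(\Lambda+K)\le\frac18$ when $d$ is small.
\end{proof}

The inequalities (\ref{boot}) are strict at $t=0$, so by continuity they hold as
long as the solution exists and $t\le1$. Together with Lemmas \ref{Lden} and
\ref{Lbar} they bound $\rho$, $1/\rho$, $\partial_x\rho$ and $u$ for fixed $a$.
Hence the solution exists on $[0,1]$, and all the estimates above hold there.

\section{The proof of Theorems \ref{T1} and \ref{T2}}\label{sec3}
\textbf{The limit $a\to0$.} Integrating (\ref{Zx}) gives
$Z\ge c(x^{\alpha\theta}-\delta^{\alpha\theta})$ on $[\delta,x_1]$. So on each
compact subinterval of $(0,\bar x)$ the functions $\rho^{\pm1}$, $r^{\pm1}$,
$\partial_x\rho$ and $q$ are bounded uniformly in $a$, and the data are uniformly
smooth. Since $\partial_tV$ and $\partial_x^2V$ are bounded, $\rho=n/\partial_xV$
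is uniformly H\"older continuous. The interior $W^{2,1}_l$ estimates for
(\ref{qeq}), written in the variables $(x,t)$, bound a H\"older norm of $q$. Then
(\ref{gid}) does the same for $\partial_x\rho$, and Schauder estimates do the same
for $\partial_tq$ and $\partial_x^2q$. Thus every sequence $a\to0$ has a
subsequence converging, locally uniformly with these derivatives, to a classical
solution of (\ref{lag}) on $(0,\bar x)\times[0,1]$ with data $(\rho_0,u_0)$. From
now on, symbols without a superscript refer to this limit. Put
$$\cL(t)=\rho(0+,t)^{1/\eta},\quad R(t)=r(0+,t),\quad b(t)=r(\bar x-,t),\quad
\cM=\cL+R^n .$$

The first estimate in (\ref{rhoup}) shows that $\cL^a\to\cL$ uniformly. Hence
(\ref{Zx})--(\ref{Wb}) and (\ref{qb})--(\ref{Jb}) hold for the limit, with
$a=\delta=0$ and $W=V$. In particular $\cL$ is nonincreasing, $R$ is
nondecreasing, $R(0)=0$, and $\cL^{1-p_0}$, $R^{n(1-p_0)}$ and $b$ are Lipschitz.
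By (\ref{Wb}),
\begin{equation}\label{compl}
\cL(t)>0\quad\Longrightarrow\quad R(t)=0 .
\end{equation}

Since $V$ increases with $x$, (\ref{Zx}) gives
$Z\ge cx^{\alpha\theta}V^{-\beta/n}$, that is,
$\partial_xV\le Cx^{-\alpha}V^{p_0}$. Therefore
\begin{equation}\label{vol}
0\le V^{1-p_0}-R^{n(1-p_0)}\le Cx^{1-\alpha}\qquad\text{on }(0,x_1].
\end{equation}
Write $\xi=x^{1/(1+\eta)}$. By (\ref{rel}), (\ref{rhoup}) and (\ref{vol}),
\begin{equation}\label{up}
\rho\le C(\cM+\xi)^\eta,\qquad V\le C(\cM+\xi)\qquad\text{on }(0,x_1].
\end{equation}
Also $\rho V\ge nx$, so $S\ge x\partial_xZ/Z$. Combining these facts with
(\ref{Zx}), we find $d_1>0$ such that
\begin{equation}\label{power}
V\asymp\xi,\qquad\rho\asymp\xi^\eta,\qquad S\ge d_1
\qquad\text{if }x\le x_1\text{ and }\xi\ge\cM(t).
\end{equation}

\medskip\noindent
\textbf{The equations in the whole space.} The map $x\mapsto r(x,t)$ carries
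$dx$ to $\rho r^{n-1}dr$ on $(R(t),b(t))$. So the weak continuity equation follows
from $\partial_tr=u$. A vector test function enters the momentum equation only
through the spherical mean $\varphi(r,t)$ of its radial component. This mean is
smooth and vanishes at $r=0$ and near $t=1$. The identity to be proved is
\begin{align}
&\iint u(\varphi_t+u\varphi_r)\,dxdt+\int u_0\varphi(r_0,0)\,dx
=\iint2c_1\rho^{\theta-1}\Big(u_r\varphi_r+(n-1)\frac{u\varphi}{r^2}\Big)dxdt\nonumber\\
&\qquad+\iint\Big\{c_2\rho^{\theta-1}\Big(u_r+(n-1)\frac ur\Big)-K\rho^{\gamma-1}\Big\}
\Big(\varphi_r+(n-1)\frac\varphi r\Big)dxdt.\label{weak}
\end{align}
By (\ref{bc}), the solutions with a core satisfy it with
$\varphi^a=\varphi-\varphi(a,t)$. The functions $\varphi^a_t$, $\varphi^a_r$ and
$\varphi^a/r$ are bounded on $r\ge a$, uniformly in $a$. It remains to check that
thin strips at the two ends of the $x$-interval contribute uniformly little. On a
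strip of length $s$, H\"older's inequality gives
$$\int(\rho^a)^{\theta-1}dx\le s^\theta\Big(\int\frac{dx}{\rho^a}\Big)^{1-\theta}\le Cs^\theta .$$
By Proposition \ref{Pen}, the viscous terms contribute $O(s^{\theta/2})$. The
pressure term is bounded, and so is $u^a$ for $x\ge x_1$. On $[\delta,x_1]$,
(\ref{rhoup}), (\ref{Wb}) and (\ref{qb}) give
$$(u^a)^2\le C(V^a+\cL^a)^{-2(1-p_0-1/n)},\qquad V^a+\cL^a\ge cy^{1/(1+\eta)} .$$
Since $\chi>0$ implies $2(1-p_0-1/n)<1+\eta$, the functions $(u^a)^2$ are
equi-integrable. This proves (\ref{weak}). The energy inequality follows from
Proposition \ref{Pen} and Fatou's lemma.

\medskip\noindent
\textbf{The cavity.} The solution cannot stay close to the state $\cM=0$.

\begin{prop}\label{Popen}
There is a constant $p\in(p_0,1)$ such that, if $\cM\le m$ on $[t_1,t_2]$ with
$m>0$, then $\Lambda(t_2-t_1)^2\le Cm^{1-p}$.
\end{prop}
\begin{proof}
For every exponent $p$,
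\begin{equation}\label{PV}
\cP_q(V^p)=V^p\Big\{\Big(p-\frac{n-1}n\Big)\frac{\tau q}{V}+p(1-p)-S(p-p_0)\Big\}.
\end{equation}
Let $\tilde q=q-\frac12d_0\Lambda V$. Use (\ref{qeq}), (\ref{qb}), (\ref{Re}),
the bound $F\le CKSV$, and (\ref{PV}) with $p=1$. For small $d$ we get
\begin{equation}\label{qt}
\tilde q\ge\tfrac12d_0\Lambda V,\qquad\cP_q\tilde q\ge c\Lambda V
\qquad\text{if }x\le x_1\text{ and }\xi\ge\cM(t).
\end{equation}
Choose $p\in(p_0,1)$ with $p\ge1-2/n$ and $p(1-p)\le\frac12d_1(p-p_0)$. In the
same region, for small $\Lambda$, (\ref{PV}) gives $\cP_q(V^p)\le0$ and
$\cP_q(1)\ge0$.

By (\ref{power}) there are constants $C_1$ and $N>1$ such that, on $[t_1,t_2]$,
$V\le C_1m$ at $\xi=m$ and $V\ge2C_1m$ at $\xi=Nm$. Here we may assume
$(Nm)^{1+\eta}\le x_1$, since otherwise $m\ge c$ and there is nothing to prove.
On the strip $m^{1+\eta}\le x\le x_1$, $t_1\le t\le t_2$, let
$$f=d_2\Lambda(t-t_1)\big(V^p-(C_1m)^p\big).$$
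Since $\tau\le CV^{2/n}$, we have $\cP_qf\le d_2\Lambda\tau V^p\le Cd_2\Lambda V$.
Moreover $f\le0$ at $t=t_1$ and at $\xi=m$, while $f\le Cd_2\Lambda V$ at $x=x_1$.
For small $d_2$, (\ref{qt}) and comparison give $q\ge\tilde q\ge f$. The particle
$\xi=Nm$ therefore satisfies $\partial_tV\ge c\Lambda(t-t_1)m^p$. By (\ref{power})
it also satisfies $V\le Cm$ at time $t_2$. Integration in time proves the claim.
\end{proof}

Let $T=\sup\{t\in[0,1]:\cL(t)>0\}$. Since $\cL$ is continuous and
$\cL(0)\asymp\varepsilon^n$, we have $T>0$. By (\ref{compl}) and continuity,
$R=0$ and $\cM\le C\varepsilon^n$ on $[0,T]$. Proposition \ref{Popen} gives
$\Lambda T^2\le C\varepsilon^{n(1-p)}$, so $T\le\frac12$ when
$\varepsilon\le\varepsilon_0(\Lambda)$. Then $\cL=0$ on $[T,1]$ and $\cM(T)=0$,
and (\ref{power}) gives part (ii) of Theorem \ref{T1}.

For $t>T$, apply Proposition \ref{Popen} on $[T,t]$ with any $m>R(t)^n$. It yields
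\begin{equation}\label{Rlow}
R(t)^{n(1-p)}\ge c\Lambda(t-T)^2>0 .
\end{equation}
For such a fixed $t$, the function $V$ is bounded away from zero and $Z(0+,t)=0$.
So (\ref{Zx}) gives $\rho\asymp x^\alpha$ and $V-R^n\asymp x^{1-\alpha}$, with
constants depending on $R(t)$. This proves part (iii). The statement about the
outer boundary comes from Lemma \ref{Lden}. Part (i) is the content of the next
lemma, whose proof is in Section \ref{sec5}.

\begin{lem}\label{Lreg}
For $t<T$ the limit solution has the regularity stated in Theorem \ref{T1}(i).
\end{lem}

Finally we prove (\ref{empty}). By (\ref{Rlow}) there is $R_0>0$ with
$R(1)\ge2R_0$ for every subsequential limit. Fix $x\in(0,x_1)$. Along a convergent
subsequence, $r^a(x,1)>R_0$ for small $a$. Since $\rho^a$ increases on
$[\delta,x_1]$, the supremum in (\ref{empty}) is at most $\rho^a(x,1)$. This tends
to $\rho(x,1)\le Cx^{k/D}$. As $x$ and the subsequence are arbitrary,
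(\ref{empty}) follows. Theorems \ref{T1} and \ref{T2} are proved.

\section{Rate of opening}\label{sec4}
In this section constants may depend on the solution and on the exponents chosen
below. We first show that the density approaches a pure power at scales between
$\cM(t)$ and $1$. The rate is then fixed by an indicial root of $\cP_q$, as in the
type II blow-up solutions of Herrero and Vel\'azquez \cite{HV}.

\begin{lem}\label{LG}
The function $\Gamma=x^{1-\alpha\theta}g$ has a positive limit $\Gamma_*$ as
$(x,t)\to(0,T)$.
\end{lem}
\begin{proof}
By (\ref{Zx}), $\Gamma\asymp1$. We claim that $\Gamma(0+,t_1)$ exists for each
$t_1<T$. Note that
$$\Gamma=\nu(x/r^n)^{1-\alpha\theta}\rho^{\theta-2}r^{1-k}\rho_r .$$
For $k=2$ the claim follows from Lemma \ref{Lreg}. For $k<2$, the limit
$\Gamma(0+,0)$ exists by (A2). On $[0,t_1]$ we have $V\asymp x$ and $u\le Cr$, so
$J(x;0,t_1)\le Cx^{(2-k)/n}\to0$. Since $A(x,\cdot)$ converges uniformly as
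$x\to0$, the claim follows from (\ref{gid}).

Now let $t_1<T<t_2$. By (\ref{gid}) and (\ref{Jb}),
$$\limsup_{x\to0}\sup_{t_1\le t\le t_2}|\Gamma(x,t)-\Gamma(x,t_1)|
\le C\big(\cM(t_1)^\chi+\cM(t_2)^\chi+t_2-t_1\big).$$
The right side tends to zero as $t_1,t_2\to T$.
\end{proof}

\begin{lem}\label{LS}
If $(x_j,t_j)\to(0,T)$ and $\cM(t_j)/V(x_j,t_j)\to0$, then
$S(x_j,t_j)\to\theta\eta$.
\end{lem}
\begin{proof}
By (\ref{up}), $\cM(t_j)/\xi_j\to0$. The functions $V_j(s)=V(x_js,t_j)/\xi_j$ and
$Z_j(s)=Z(x_js,t_j)/\xi_j^{\theta\eta}$ satisfy
$$V_j'=nZ_j^{-1/\theta},\qquad
Z_j'=\frac\theta\nu\Gamma(x_js,t_j)\,s^{\alpha\theta-1}V_j^{-\beta/n}.$$
By (\ref{power}) and Lemma \ref{LG}, every subsequence has a further subsequence
converging in $C^1_{\rm loc}(0,\infty)$ to a solution $(\hat V,\hat Z)$ of this
system with $\Gamma=\Gamma_*$. It satisfies $\hat V\asymp s^{1/(1+\eta)}$ and
$\hat Z\asymp s^{\theta\eta/(1+\eta)}$. Let $v_-$ and $v_+$ be the infimum and
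supremum of $s^{-1/(1+\eta)}\hat V$. Integrating the two equations from $s=0$
gives
$$Qv_-^{p_0}\le v_-\le v_+\le Qv_+^{p_0}$$
with one and the same constant $Q$. Since $p_0<1$, this forces $v_-=v_+$. So
$\hat V$ and $\hat Z$ are pure powers, and
$\hat V\hat Z'/(\hat V'\hat Z)=\theta\eta$.
\end{proof}

The polynomial $p(1-p)-\theta\eta(p-p_0)$ has one root $p_*$ in $(p_0,1)$. It is
positive on $(p_0,p_*)$ and negative on $(p_*,1)$. Substitution shows that
$\sigma=n(1-p_*)$.

\begin{lem}\label{Lsharp}
Near $(x,t)=(0,T)$ the following hold.
\begin{enumerate}
\item[(a)] If $p_*<p<1$, then $q\ge cV^p$ where $V\ge C\cM$.
\item[(b)] If $p_0<p<p_*$, then $q\le C(V+\cM)^p$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\Phi=\Phi(z)$ write $\cE\Phi=-z^2\Phi''-S(z\Phi'-p_0\Phi)$. By Lemma \ref{LS}
there are $z_1\ge2$, $e_p>0$ and a set
$\mathcal U=\{|t-T|\le t_*,\ V\le V_1\}$ with the following property. At the
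points of $\mathcal U$ where $V\ge z_1\cM$, we have $\xi\ge\cM$ and
\begin{equation}\label{Ez}
\cE(z^p)\le-2e_pz^p\ \text{ in case (a)},\qquad
\cE(z^p)\ge3e_pz^p\ \text{ in case (b)}.
\end{equation}
Let $m=\cM+\epsilon$ with $\epsilon>0$ small, so that $|m'|\le Cm^{p_0}$. For
$f=m^p\Phi(z)$ with $z=V/m$,
\begin{equation}\label{Pf}
m^{-p}\cP_qf=\cE\Phi+\frac{\tau m'}{m}(p\Phi-z\Phi')
+\frac{\tau q}{V}\Big(z\Phi'-\frac{n-1}n\Phi\Big).
\end{equation}
Both profiles below equal $z^p$ for $z\ge2z_2$, where $z_2>z_1$ is a large
constant. So the second term vanishes for $z\ge2z_2$. By (\ref{Re}),
$\tau|m'|/m\le Cm^\chi$ for $z\le2z_2$, and $\tau q/V\le C(V+m)^\chi$. Once $\Phi$
is fixed, we can make both coefficients as small as we wish by decreasing first
$V_1$, and then $t_*$ and $\epsilon$. We also arrange $z_1m<V_1$. Let $\zeta$ be a
smooth function with $0\le\zeta\le1$, $\zeta=1$ on $[0,1]$ and $\zeta=0$ on
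$[2,\infty)$.

(a) Take $\Phi=z^p-z_1^p\zeta(z/z_2)$ for $z\ge z_1$. For $z\le z_2$ the second
term contributes $-p_0Sz_1^p\le0$ to $\cE\Phi$. For $z\ge z_2$ it contributes at
most $Cz_1^p\le e_pz^p$, if $z_2$ is large. Thus $\cE\Phi\le-e_pz^p$, and
(\ref{Pf}) gives $\cP_qf\le0$ in $\mathcal U\cap\{z\ge z_1\}$. On the parabolic
boundary of this region $f\le C\tilde q$, with $C$ independent of $\epsilon$.
Indeed, $f=0$ at $z=z_1$, and $V\ge\cM(T-t_*)>0$ on the rest of that boundary. By
(\ref{qt}) and comparison, $f\le C\tilde q\le Cq$ in the region. Letting
$\epsilon\to0$, we obtain $q\ge cV^p$ for $V\ge2z_1\cM$.

(b) Here we compare with the solutions $q^a$, for which the inner boundary
condition is known. Fix $\epsilon$ and take $a$ small in the convergent
subsequence. Then $\cL^a\le m$, so the coefficients in (\ref{Pf}) obey the same
bounds. By (\ref{vol}), the set $\{z_1m\le V^a\le V_1\}$ lies in a compact subset
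of $\{x>0\}$ independent of $a$. There $S^a\to S$ and $V^a\to V$ uniformly. So
(\ref{Ez}) holds for $S^a$ when $z\ge z_1$, with $2e_p$ in place of $3e_p$. For
$z\le z_1$ we use only $S^a\ge0$.

Take $\Phi=z^p+Nz^{p_0/2}\zeta(z/z_2)$, with $N$ so large that
$z\Phi'\le p_0\Phi$ on $(0,z_1]$. On that interval
$\cE\Phi\ge-z^2\Phi''\ge c\Phi$. On $[z_1,z_2]$ the same bound follows from
(\ref{Ez}) and $\cE(z^{p_0/2})\ge cz^{p_0/2}$. For $z\ge z_2$ the second term of
$\Phi$ changes $\cE\Phi$ by at most $CNz^{p_0/2}\le e_pz^p$, if $z_2$ is large.
Hence $\cE\Phi\ge c\Phi$ throughout. By (\ref{Pf}), and since $F^a\ge0$, every
positive multiple of $f$ is a supersolution in $\mathcal U$. At the core $q^a=0$.
At $V=V_1$ and at $t=T-t_*$ we have $q^a\le CV^{p_0}\le Cf$, with $C$ independent
of $a$ and $\epsilon$. Therefore $q^a\le Cf\le C(V^a+m)^p$ in $\mathcal U$. Let
$a\to0$ and then $\epsilon\to0$.
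\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $t\ne T$ be close to $T$ and put $m=\cM(t)$. Then $\cM\le m$ between $t$
and $T$.

Take $p>p_*$ and a large constant $N$. By (\ref{power}), the particle $\xi=Nm$ has
$V\asymp Nm$ between these times, so Lemma \ref{Lsharp}(a) applies to it. Thus
$m^p|t-T|\le Cm$.

Take $p<p_*$. If $t>T$, Lemma \ref{Lsharp}(b) gives $V(x,t)-V(x,T)\le Cm^p(t-T)$
for small $x$. Letting $x\to0$, we get $m\le Cm^p(t-T)$. If $t<T$, consider the
particle $\xi=m/N$. By (\ref{Wb}), $V(x,t)\le nN^{-\eta}\xi$, and by
(\ref{power}), $V(x,T)\asymp\xi$. For large $N$ it follows that
$V(x,T)-V(x,t)\ge cm$. Lemma \ref{Lsharp}(b) again gives $m\le Cm^p(T-t)$.

Letting $p\to p_*$ from both sides, we obtain
$$\lim_{t\to T}\frac{\log\cM(t)}{\log|t-T|}=\frac1{1-p_*}=\frac n\sigma .$$
Since $\cM=R^n$ for $t>T$ and $\cM=\rho(0,t)^{1/\eta}$ for $t<T$, the theorem
follows.
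\end{proof}

\section{Appendix}\label{sec5}
The first three proofs use the notation of Section \ref{sec2}.

\subsection{Proof of Lemma \ref{Lden}}
\begin{proof}
Outside $(x_1,x_2)$, (\ref{boot}) gives $\frac12\le g/g_0^a\le\frac32$. With
(\ref{g0}) this proves (\ref{Zx}). In particular $\rho$ increases on
$[\delta,x_1]$, and (\ref{Wb}) follows from $W=n\int_\delta^x\rho^{-1}$. Insert
$x\ge y$ and $V\ge ny/\rho$ into (\ref{Zx}). We get
\begin{equation}\label{Zx2}
\partial_xZ\le Cy^{k/n-1}\rho^{\beta/n},\qquad\text{that is,}\qquad
\partial_x\rho^{D/n}\le Cy^{k/n-1}.
\end{equation}
Integration gives the first part of (\ref{rhoup}). As $y\le\rho W$, it follows that
either $\rho^{D/n}\le2\cL^{\eta D/n}$ or $\rho^{D-k}\le CW^k$. This is the second
part. If $W\le\cL$, then $\rho\asymp\cL^\eta$ and $y\asymp\cL^\eta W$. So
(\ref{Zx2}) gives
$$\frac{WZ_V}{Z}\le C\rho W\,y^{k/n-1}\rho^{-D/n}
\le CW^{k/n}\cL^{-\eta(D-k)/n},$$
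which is (\ref{flat}).

At $x=x_1$ we have $W\ge\frac25$, so (\ref{Wb}) gives $\cL\le C$. Hence $\rho\le C$
on $[\delta,x_1]$. The interval $G=\{\frac18\le V_0\le\frac78\}$ has length
comparable to $1$, and $|\partial_xZ|\le C$ on it by (\ref{g0}) and (\ref{boot}).
Beyond $x_2$ the density decreases. Thus $\rho\le C$ everywhere. For $x'\in G$,
$$2\ge n\int_G\frac{dx}{\rho}\ge n\int_G\big(Z(x',t)+C|x-x'|\big)^{-1/\theta}dx .$$
Because $\theta\le1$, this implies $Z(x',t)\ge c$. On $[\delta,x_1]$, (\ref{Zx})
bounds $\partial_xZ$ by a constant depending on $a$. So the same argument bounds
$\rho(\delta,t)$ from below in terms of $a$.

At $x=\bar x-\delta$ the boundary condition gives
$$\partial_t\log(r^\beta Z)=\theta(p_0q/V-q_V)=-\theta A/\gamma .$$
Hence $Z\asymp\rho_0^\theta$ at this point. On $[x_2,\bar x-\delta]$ we have
$-\partial_xZ\asymp-\partial_x\rho_0^\theta$. Integrating inward from the boundary
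gives $Z\asymp\rho_0^\theta$ on that interval. Together these lower bounds prove
the last assertion.
\end{proof}

\subsection{Proof of Lemma \ref{Lbar}}
\begin{proof}
We use three zones. By (\ref{boot}) and Lemma \ref{Lden}:
\begin{itemize}
\item in the inner zone $V\le\frac14$, we have $x\le x_1$ and $S\ge0$;
\item in the middle zone $\frac14\le V\le\frac45$, we have $\tau\ge c$ and $|S|\le C$;
\item in the outer zone $V\ge\frac45$, which contains the outer boundary, $S\le0$.
\end{itemize}
Everywhere $V\le2$ and $A\le CK$. Fix a smooth concave nondecreasing $\Psi$ with
$\Psi(s)=s$ for $s\le\frac14$ and $\Psi$ constant for $s\ge\frac12$. The constant
$N$ below is chosen large first. Then $\Lambda$ and $K/\Lambda$ are taken small.

\emph{Lower barrier.} Let $f=\Lambda e^{-Nt}\Psi(W)$. Then
$f_t+ff_V\le(1-N)f$. In the inner zone,
$$\cP_ff+F\le-SV\big\{(1-p_0)\Lambda e^{-Nt}-A/\theta\big\}\le0 .$$
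In the middle zone, $\cP_ff+F\le(C-c(N-1))f+CK\le0$. In the outer zone $f_V=0$, so
$\cP_ff+F\le S(p_0f+AV/\theta)\le0$, and $f_V-p_0f/V\le0\le A/\gamma$. Also $f=0$ at
the core, and $f\le q$ at $t=0$ by (\ref{data2}) and (A3). Hence
$q\ge f\ge d_0\Lambda W$. In particular $q_V\ge0$ at the core. The continuity
equation there reads
\begin{equation}\label{Lp}
\eta\cL'=-\cL\,q_V|_{x=\delta},
\end{equation}
so $\cL$ is nonincreasing.

\emph{Upper barrier.} Put $B=2nM\Lambda e^{Nt}$, $\ell=d_3\cL$, $U=\ell+a^n$ and
$z=W/\ell$. Here $d_3\le1$ is a small constant, such that in particular
$U\le\frac14$. Define
$$f_1=B\big(V^{p_0}+V-\Psi(V)\big),\qquad
f_2=4BU^{p_0}H(z)\quad(0\le z\le1),$$
where $H(z)=z-\frac14(1-p_0)z^{1+k/n}$. On $(0,1]$,
$$\tfrac34z\le H\le z,\qquad0\le H'\le1,\qquad zH'\ge p_0H,\qquad
-H''=c\,z^{k/n-1}.$$
Let $f=\min\{f_1,f_2\}$ for $z\le1$ and $f=f_1$ for $z\ge1$. At $z=1$ we have $V=U$
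and $f_2\ge3f_1$, so $f=f_1$ near $z=1$.

We first check $f_2$. Since $\ell'\le0$ and $zH'\ge p_0H$, we have
$\partial_tf_2\ge0$ at fixed $V$. With $\Omega=4BU^{p_0}/\ell$,
$$0\le f_2\le\Omega W,\qquad0\le\partial_Vf_2\le\Omega,\qquad
-\partial_V^2f_2=c\,\Omega z^{k/n}/W .$$
Dropping nonnegative terms and using (\ref{flat}), we get
$$\frac{W}{\Omega V^2}(\cP_{f_2}f_2+F)\ge
\big(c-Cd_3^{k/n}\big)z^{k/n}-\tau\Omega\frac{W^3}{V^3}.$$
Fix $d_3$ so that the bracket is at least $c/2$. We have $V\ge zU$, and
$\tau\le CU^{(1-\theta)\eta}V^{2/n}$ by (\ref{rhoup}). Therefore
$$\tau\Omega\frac{W^3}{V^3}\le CBU^{(1-\theta)\eta+p_0}z^3\ell^2(zU)^{2/n-3}
\le CBU^\chi z^{2/n}.$$
Since $k\le2$ and $\chi>0$, the function $f_2$ is a supersolution for small
$\Lambda$.

Next we check $f_1$ at the points of the inner zone where $f=f_1$. There
$V\ge c\cL$. Indeed, if $V<\ell$, then $U\le2\ell$, and $f_1\le f_2$ gives
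$V^{p_0}\le8\ell^{p_0-1}V$. Hence $\tau V^{p_0-1}\le CV^\chi$ by (\ref{rhoup}). As
$V\partial_Vf_1=p_0f_1$ in this zone,
$$\cP_{f_1}f_1+F\ge f_1\big\{p_0(1-p_0)-CBV^\chi\big\}\ge0 .$$
For $V\ge\frac14$ and small $\Lambda$, the term of $\cP_{f_1}f_1$ containing $\tau$
is at least $(N-1)\tau f_1$. In the middle zone this dominates the other terms of
$\cP_{f_1}f_1+F$, which are bounded by $Cf_1$. In the outer zone $f_1$ is concave
and
$$V\partial_Vf_1-p_0f_1\ge(1-p_0)BV\ge AV/\theta .$$
Since $S\le0$, this gives both the differential inequality and the inequality at
the outer boundary.

At the core $f=0=q$, and at $t=0$ we have $f\ge\frac12BW\ge q$. So $q\le f$. For
$V\ge\ell$ we use $q\le f_1$, and for $V<\ell$ we use
$q\le f_2\le8B\ell^{p_0-1}V$. This proves (\ref{qb}). Finally, $q_V\le\Omega$ at the
core, and (\ref{Lp}) gives (\ref{Lb}).
\end{proof}

\subsection{Proof of Lemma \ref{Line}}
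\begin{proof}
We have $\cI=\frac1nx^{1-\alpha\theta}V^{(\beta+2)/n-2}q\ge0$, and $V$ is
nondecreasing along each particle path. By (\ref{rel}),
$$\frac{2-k}{n}+\eta(1-\alpha\theta)+p_0-1=\chi .$$
Let $2\delta\le x\le x_1$ and put $Y=(x/V)^{1/\eta}$. Since
$x\le2y\le C(\cL+V)^\eta V$, we have $Y\le C(\cL+V)\le C$. So (\ref{qb}) gives
$q\le C\Lambda V(V+Y)^{p_0-1}$. Substituting $x=VY^\eta$, we get
$$\cI\le C\Lambda V^{(2-k)/n}Y^{\eta(1-\alpha\theta)}(V+Y)^{p_0-1}.$$
Consequently
$$\cI\le C\Lambda\Big(\frac xV\Big)^{\chi/\eta}\ \text{ if }V^{1+\eta}\le x,\qquad
\cI\le C\Lambda V^\chi\Big(\frac{x}{V^{1+\eta}}\Big)^{1-\alpha\theta}
\ \text{ if }V^{1+\eta}\ge x .$$
In the second bound replace $V^\chi$ by $V(x,t_2)^\chi$. Both bounds are then
negative powers of $V$. Integrating them against $dV/V$ gives (\ref{Jb}), and hence
$J\le C\Lambda$.

For $x\ge x_1$ we have $V\asymp1$ and $q\le C\Lambda$, so $J\le C\Lambda$. For
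$x\le2\delta$ we have $\cI\le C\Lambda\delta^{1-\alpha\theta}a^{-2n}=C\Lambda a$,
while $\log V$ increases by at most $\log(2/a^n)$. Again $J\le C\Lambda$.
\end{proof}

\subsection{Proof of Lemma \ref{Lreg}}
\begin{proof}
Work on a compact subset of $\{r<b(t),\ 0\le t<T\}$, with constants depending on it
and on the solution. By (\ref{Zx})--(\ref{Wb}) and (\ref{qb}), the density is
continuous and positive there, $x\asymp r^n$, and
$$|\rho_r|\le Cr^{k-1},\qquad0\le u\le Cr .$$
So $\nabla\rho\in L^\infty_tL^l_{\mathrm x}$ for some $l>n$. Regard $\omega=u/r$ and
$\Theta=\nu\rho^{\theta-2}\rho_r/r$ as radial functions on $\mathbb{R}^{n+2}$, and
let $D_t=\partial_t+\omega r\partial_r$. Since $g=r^{\kappa+1}\Theta$, for $r>0$ the
equations (\ref{lag}) and (\ref{gid}) give
\begin{align}
D_t\omega+\omega^2&=\nu\rho^{\theta-1}\Delta\omega
+\Theta\,(\theta r\omega_r+D\omega-A),\label{om}\\
D_t(\Theta+\omega)&=-\omega^2-\big((\kappa+1)\omega+A\big)\Theta .\label{Th}
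\end{align}
Here $\omega$ is bounded and $|\Theta|\le Cr^{k-2}$. Interior estimates for
(\ref{om}) on parabolic cylinders of size comparable to $r$ give
$|r\omega_r|\le C$. They hold up to $t=0$ by (A3). Thus $\nabla\vec u$ is bounded.

Let $k=2$. Then (\ref{om}) is a linear uniformly parabolic equation for $\omega$
with bounded coefficients, a continuous leading coefficient and a drift of size
$O(r)$. The line $r=0$ is removable for bounded solutions, as comparison with small
multiples of $e^{Ct}/r$ shows. So $\omega\in W^{2,1}_l$ locally for every
$l<\infty$, and $\omega$ and $\nabla\omega$ are H\"older continuous. By (\ref{Th})
and the smoothness of the data, $\Theta$ has as many H\"older continuous space
derivatives as $\omega$ and $\rho$ have. By the definition of $\Theta$, the density
has one more. Schauder estimates for (\ref{om}) then raise the regularity of
$\omega$. Iteration gives smoothness in space, and the equations give smoothness in
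time. So $\rho$ and $\omega$ are smooth functions of $(r^2,t)$, and $\rho$ and
$\vec u=\omega\mathrm x$ are $C^\infty$.
\end{proof}

\end{document}
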